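\documentclass[11pt]{amsart}
\usepackage[a4paper, lmargin=1in, rmargin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}

\title{On moments of the least negative prime Hecke eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p_f$ be the least prime at which a newform $f$ of weight $k$ and level $N$ has a negative Hecke eigenvalue. Voros computed the mean of $p_f$ under GRH. We prove unconditionally that $p_f\ll k^AN^{1-\delta}$, with exponent $79/80+\eps$ when $N$ is square-free. We deduce asymptotic formulae in the level aspect, with an error term, for moments of $p_f$ of order greater than one. For square-free level and arbitrary weight, we show that each moment takes its predicted value outside a set of $O(\log\log X)$ pairs $(k,N)$ with $kN\le X$.
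\end{abstract}

\maketitle

\section{Introduction and statement of results}

For an even integer $k\ge2$ and an integer $N\ge1$, write $H_k^*(N)$ for the set of normalised newforms of weight $k$, level $N$ and trivial character. The Hecke eigenvalues of $f\in H_k^*(N)$ are the real numbers $\lambda_f(n)$ in the expansion
\[
f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e^{2\pi inz},
\]
and $|\lambda_f(p)|\le2$ by Deligne's theorem. Let $n_f$ be the least integer, and $p_f$ the least prime, at which $\lambda_f$ is negative.

Following Iwaniec, Kohnen and Sengupta \cite{IKS} and Kowalski, Lau, Soundararajan and Wu \cite{KLSW}, Matom\"aki \cite{Mat} proved that $n_f\ll(k^2N)^{3/8}$. Less is known about $p_f$. Thorner's effective Sato--Tate theorem \cite{Tho} bounds it by an unspecified power of $kN$. Here we study its moments,
\[
\mathcal M_r(k,N)=\frac1{|H_k^*(N)|}\sum_{f\in H_k^*(N)}p_f^{\,r}\qquad(r>0).
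\]
Let $p_i$ be the $i$th prime. Assuming the Generalised Riemann Hypothesis (GRH) for symmetric power $L$-functions, Voros \cite[Theorem 1.1]{Vor} showed that $\mathcal M_1(k,N)\to\sum_ip_i/2^i$ as $k+N\to\infty$ with $N$ square-free.

The family has about $kN$ members, so no moment of order $r>1$ can stay bounded unless \emph{every} $p_f$ is smaller than $kN$ by a power. Our first theorem passes this threshold in the level aspect, with no hypothesis. Let $q_1<q_2<\cdots$ be the primes whose squares do not divide $N$.

\begin{theorem}\label{thm:moments}
\begin{enumerate}
\item[(i)] There is an absolute constant $\delta>0$ such that, for $0<r\le1+\delta$, all large $N$ and all even $k\le N^\delta$,
\[
\mathcal M_r(k,N)=\left(1+O_r\left(\frac{(\log\log N)^3}{\log N}\right)\right)\sum_{i\ge1}\frac{q_i^r}{2^i}.
\]
\item[(ii)] For $0<r<80/79$ there is $\delta_r>0$ such that, for all large square-free $N$ and all even $k\le N^{\delta_r}$,
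\begin{equation}\label{eq:main}
\mathcal M_r(k,N)=\sum_{i\ge1}\frac{p_i^r}{2^i}+O_r\left(\frac1{\log kN}\right).
\end{equation}
\end{enumerate}
\end{theorem}

Most of the work goes into the following bound for individual forms.

\begin{theorem}\label{thm:pointwise}
There are absolute constants $A,\delta_0>0$ such that $p_f\ll k^AN^{1-\delta_0}$ for all $k$, $N$ and $f\in H_k^*(N)$. If $N$ is square-free, then $p_f\ll_\eps k^AN^{79/80+\eps}$.
\end{theorem}

If a very thin exceptional set is allowed, the restrictions on $r$ and $k$ can both be dropped. This is the analogue of a theorem of Linnik \cite{Lin} on quadratic non-residues; compare Duke and Kowalski \cite{DK}.

\begin{theorem}\label{thm:all}
Let $r>0$. There is a set of pairs $(k,N)$, containing $O_r(\log\log X)$ pairs with $kN\le X$ for every $X\ge10$, outside which \eqref{eq:main} holds for all even $k$ and all square-free $N$.
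\end{theorem}

Averaging over the level as well, we reach the variance with no exceptional set.

\begin{corollary}\label{cor:variance}
Fix $k$ and $0<r<160/79$. The mean of $p_f^{\,r}$ over all newforms of weight $k$, trivial character and square-free level at most $X$ tends to $\sum_ip_i^r/2^i$ as $X\to\infty$.
\end{corollary}

\begin{remark}
One expects $\mathcal M_r(k,N)\sim\sum_iq_i^r/2^i$ for every $r$ as $kN\to\infty$. By Lemmas \ref{lem:bulk} and \ref{lem:few} this is equivalent to $p_f\ll_\eps(kN)^\eps$, which we do not prove. Nor do we save a power of $kN$ when the weight is large compared with the level. In that range our only result on moments is Theorem \ref{thm:all}.
\end{remark}

Section \ref{sec:motivation} gives background and explains the method. In Section \ref{sec:main} we deduce the results above from three lemmas and a bound for the adjoint $L$-function. The lemmas are proved in Section \ref{sec:aux}, and the bound in Section \ref{sec:adjoint}.

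\section{Motivation}\label{sec:motivation}

Erd\H os \cite{Erd} proved that the least quadratic non-residue modulo a prime has mean $\sum_ip_i/2^i$, as it would if the Legendre symbols at small primes were independent fair coins. The same model applies to the signs of $\lambda_f(p)$. Throughout we write
\[
N=MR,\qquad M=\prod_{p\,\|\,N}p .
\]
Then $\lambda_f(p)=0$ for $p\mid R$, and $-\sqrt p\,\lambda_f(p)$ is the Atkin--Lehner sign for $p\mid M$. Kumar, Mondal, Ross and Xue \cite[Lemma 2.1]{KMRX} show that for $(m,N)=1$ the sum of $\lambda_f(m)$ over the newforms with a given pattern $\sigma$ of Atkin--Lehner signs is
\[
\mathbf 1_{m=\square}\,m^{-1/2}D_\sigma+O_\eps(m^{1+\eps}N^{1/2+\eps}).
\]
Here $D_\sigma$ is explicit, it does not depend on the signs at $p\mid M$, and $\sum_\sigma D_\sigma\asymp k\varphi(N)$. So for large $kN$ we have $|H_k^*(N)|\asymp k\varphi(N)$ and
\begin{equation}\label{eq:trace}
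\frac1{|H_k^*(N)|}\sum_{f}\lambda_f(n)=\frac{\mathbf 1_{n=\square}}{\sqrt n}+O\big(n^2(kN)^{-1/3}\big)\qquad\text{if }(n,R)=1 .
\end{equation}
The main term is the expectation in a model where the $\lambda_f(p)$ are independent. For $p\nmid N$ they follow the $p$-adic Plancherel measure, which is symmetric and has uniformly bounded density. For $p\mid M$ they are uniform on $\{\pm p^{-1/2}\}$. In this model $p_f=q_i$ with probability $2^{-i}$.

The difficulty is to exclude a single form with very large $p_f$. If $\lambda_f(p)\ge0$ up to a point well beyond $kN^{1/2}$, then the convexity bound for $L(s,f)$ forces nearly all of these eigenvalues to be tiny. To contradict this we need a lower bound for $\sum_{n\le x}\lambda_f(n)^2$, and this sum is governed by the adjoint lift $\Pi=\operatorname{Ad}f$ of Gelbart and Jacquet \cite{GJ}.

Recall that $\Pi$ is an everywhere tempered, self-dual automorphic representation of $\GL_3$ with trivial central character. The function $L(s,\Pi)$ is entire, and $\lambda_\Pi(p)=\lambda_f(p^2)$ for $p\nmid N$. At $p\mid M$ the component $\Pi_p$ is the Steinberg representation, of conductor $p^2$. The representation $\Pi$ is cuspidal unless $f$ has complex multiplication, which forces $M=1$. If $p^n\,\|\,N$ then $\Pi_p$ has conductor at most $p^{n+1}$ \cite[\S1.4]{NPS}, so $\Pi$ has conductor at most $M^2R^{3/2}$. The convexity bound therefore reads
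\begin{equation}\label{eq:convex}
B_f^2\ll_\eps(kN)^\eps\,kMR^{3/4},\qquad\text{where}\quad B_f:=\max_{t\in\R}e^{-t^2}|L(\tfrac12+it,\Pi)| .
\end{equation}
We shall see that $p_f$ is essentially at most $kN^{1/2}+B_f^2$. For square-free $N$ the bound \eqref{eq:convex} thus stops exactly at the size of the family. The second moment of Iwaniec and Michel \cite{IM} gives the same exponent, and weak subconvexity \cite{Sou} saves only logarithms. Mitra \cite{Mit} saves a power for certain forms of level $p^2$ with non-trivial character, which are not the forms considered here.

We obtain the saving we need by integrating a vector in $\Pi$ against an Eisenstein series on $\GL_4$ and amplifying the Eisenstein series. Amplified periods on such pairs of groups, in the manner of Iwaniec and Sarnak \cite{IS}, have been developed by Nelson \cite{Nel}, Marshall \cite{Mar}, and Hu and Nelson \cite{HN}. The truncation of the period and the use of Sobolev norms follow Michel and Venkatesh \cite{MV}. The feature specific to our situation is the choice of vector at $p\mid M$, which is fixed by the stabiliser of a plane in $\F_p^4$. With this vector, trivial estimates recover the convexity bound. The saving then comes from cancellation on the Grassmannian of planes (Lemma \ref{lem:finite}).

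\section{Proof of main results}\label{sec:main}

The first lemma evaluates the contribution of the typical forms, and the second shows that there are very few others.

\begin{lemma}\label{lem:bulk}
Let $r>0$ and $\eta=1/(800r)$, and let $X=kN$ be large. Then
\[
\frac1{|H_k^*(N)|}\sum_{\substack{f\in H_k^*(N)\\p_f\le X^\eta}}p_f^{\,r}=\left(1+O_r\left(\frac{(\log\log X)^3}{\log X}\right)\right)\sum_{i\ge1}\frac{q_i^r}{2^i}.
\]
For square-free $N$ the factor $(\log\log X)^3$ may be omitted.
\end{lemma}

\begin{lemma}\label{lem:few}
Let $\eta>0$.
\begin{enumerate}
\item[(i)] The number of $f\in H_k^*(N)$ with $p_f>(kN)^\eta$ is $O_\eta(2^{\omega(N)})$.
\item[(ii)] The union of the sets $H_k^*(N)$ with $kN\le X$ and $N$ square-free contains $O_\eta(1)$ forms with $p_f>X^\eta$.
\end{enumerate}
\end{lemma}

The remaining forms are controlled by the next two statements.

\begin{lemma}\label{lem:reduce}
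For every $f\in H_k^*(N)$ we have $p_f\ll_\eps(kN)^\eps(kN^{1/2}+B_f^2)$.
\end{lemma}

\begin{proposition}\label{prop:adjoint}
There is an absolute constant $A\ge1$ such that $B_f^2\ll_\eps(kR)^AM^{79/80+\eps}$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:pointwise}}
We apply Lemma \ref{lem:reduce}. If $R=1$, Proposition \ref{prop:adjoint} gives the stated exponent. If $R\le N^{1/(160A)}$, it gives $B_f^2\ll k^AN^{159/160+\eps}$. Otherwise \eqref{eq:convex} gives $B_f^2\ll k^{1+\eps}N^{1-1/(640A)+\eps}$. \qed

\subsection{Proof of Theorem \ref{thm:moments}}
By Lemma \ref{lem:few}(i) and Theorem \ref{thm:pointwise}, the forms left out of Lemma \ref{lem:bulk} contribute
\[
\ll_r\frac{2^{\omega(N)}(k^AN^{1-\delta_0})^r}{k\varphi(N)}
\]
to $\mathcal M_r(k,N)$. This is at most a negative power of $N$ if $r\le1+\delta$, $k\le N^\delta$ and $\delta$ is small. For (ii), replace $1-\delta_0$ by $79/80+\eps$. \qed

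\subsection{Proof of Theorem \ref{thm:all} and Corollary \ref{cor:variance}}
Take $\eta=1/(800r)$. By Lemma \ref{lem:few}(ii), applied with $\eta/2$, there are $O_r(1)$ forms of square-free level with $X^{1/2}<kN\le X$ and $p_f>(kN)^\eta$. Hence there are $O_r(\log\log X)$ with $kN\le X$ and $p_f>(kN)^\eta$. For every large pair $(k,N)$ having no such form, Lemma \ref{lem:bulk} is \eqref{eq:main}. This proves the theorem.

In the corollary the number of forms is $\asymp_kX^2$, and those with $p_f>(kN)^\eta$ contribute $O(X^{79r/80+\eps})=o(X^2)$ to the sum. Lemma \ref{lem:bulk} handles the rest. \qed

\section{Proof of auxiliary results}\label{sec:aux}

\subsection{Proof of Lemma \ref{lem:bulk}}
Write $\mathbb P$ for the uniform probability on $H_k^*(N)$. Let $j\le J:=\lfloor(\log X)^{1/3}\rfloor$, so that $q_j\ll\log X$, and put $D=\lfloor\log X/(30j\log q_j)\rfloor$. For each $i\le j$ let $\chi_i$ be the indicator of one of the two events $\lambda_f(q_i)\ge0$ and $\lambda_f(q_i)<0$.

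If $q_i\nmid N$, the Beurling--Selberg construction, used as in \cite{MS}, gives $P_i^-\le\chi_i\le P_i^+$. Here the $P_i^\pm$ are linear combinations of the $\lambda_f(q_i^a)$, $a\le D$, with bounded coefficients and with mean $1/2+O(1/D)$ in the model. If $q_i\mid M$ we take $P_i^+=P_i^-=\chi_i=(1\pm\sqrt{q_i}\lambda_f(q_i))/2$. Then
\[
\prod_iP_i^+-\sum_i(P_i^+-P_i^-)\prod_{l\ne i}P_l^+\le\prod_i\chi_i\le\prod_iP_i^+ .
\]
Both outer expressions are combinations of $\lambda_f(n)$ with $n\le X^{1/30}$, and their coefficients have total size $X^{o(1)}$. By \eqref{eq:trace}, the mean of $\prod_i\chi_i$ is $2^{-j}(1+O(j/D))+O(X^{-1/4})$. Therefore
\begin{equation}\label{eq:small}
\mathbb P(p_f=q_j)=2^{-j}\left(1+O\left(\frac{j^2\log q_j}{\log X}\right)\right),\qquad\mathbb P(p_f>q_J)\ll2^{-J}.
\end{equation}
We multiply the first formula by $q_j^r$ and sum over $j\le J$. For square-free $N$ the errors add up to $O_r(1/\log X)$. In general the terms with $j\ge C_r\log\log X$ contribute $O_r(1/\log X)$ if $C_r$ is large, and the other terms have the relative error stated in the lemma. The tail $\sum_{j>J}q_j^r/2^j$ is negligible.

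Put $z=(\log X)^3$. By \eqref{eq:small} the forms with $q_J<p_f\le z$ contribute $O(z^r2^{-J})$, which is negligible too. For the remaining forms, choose $m=\lceil(\log X)^2\rceil$ primes $p\le z$ not dividing $N$, and let
\[
S_f=\sum_p\big(2\lambda_f(p)-\lambda_f(p^2)+p^{-1}\big),
\]
summed over these primes. Since $2x-(x^2-1)\ge1$ on $[0,2]$, we have $S_f\ge m$ whenever $p_f>z$. In the model the summands are independent, bounded and of mean zero, so the $2l$th moment is at most $(Clm)^l$. Take $l=\lfloor\log X/(100\log z)\rfloor$. Then $S_f^{2l}$ is a combination of $\lambda_f(n)$ with $n\le X^{1/25}$, with coefficients of total size at most $(8m)^{2l}$. So \eqref{eq:trace} gives
\[
\mathbb P(p_f>z)\ll(Cl/m)^l+X^{-1/4}\ll X^{-1/400}.
\]
The forms with $z<p_f\le X^\eta$ therefore contribute $O(X^{-1/800})$. \qed

\subsection{Proof of Lemma \ref{lem:few}}
Let $kN\le X$ and $\mathcal L=\log X$. We may assume that $X$ is large. Fix a smooth function $w\ge0$ of integral $1$ supported in $[\eta/2,\eta]$. Then $\hat w(s)=\int w(u)e^{su}\,du$ is $O_\eta((1+|s|)^{-3})$ for $\Re s\le0$. For $\pi=f$ and $\pi=\Pi$ the explicit formula gives
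\begin{equation}\label{eq:explicit}
\sum_{p\nmid N}\frac{\lambda_\pi(p)\log p}p\,w\Big(\frac{\log p}{\mathcal L}\Big)=-\mathcal L\sum_\rho\hat w((\rho-1)\mathcal L)+O_\eta(1),
\end{equation}
where $\rho$ runs over the non-trivial zeros of $L(s,\pi)$. By Linnik's density lemma there are $O(t\mathcal L)$ zeros with $|\rho-1|\le t$ when $1/\mathcal L\le t\le1$. For $t\ge1$ there are $O(t\log(Xt))$. So if no zero lies in the disc $|s-1|\le C/\mathcal L$, then \eqref{eq:explicit} is $O_\eta(1+\mathcal L/C^2)$.

If $p_f>X^\eta$, then $2\lambda_f(p)-\lambda_\Pi(p)\ge1$ for every prime in the sum. The corresponding combination of the left-hand sides is then at least $(1+o(1))\mathcal L$. Hence, for a suitable $C=C(\eta)$, either $L(s,f)$ or $L(s,\Pi)$ vanishes in the disc.

Brumley, Thorner and Zaman \cite{BTZ} prove that the cuspidal representations of $\GL_2$ and $\GL_3$ of analytic conductor at most $Q$ have in total $O((QT)^{c(1-\sigma)})$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le T$, where $c$ is absolute. So only $O_\eta(1)$ of those with conductor $X^{O(1)}$ have a zero in the disc. If $f$ has complex multiplication, then $\Pi=\chi\boxplus\pi'$, where $\pi'$ is cuspidal on $\GL_2$ with quadratic central character $\chi$. The zero cannot come from $L(s,\chi)$, because Dirichlet $L$-functions have no zeros in $\Re s>7/8$ \cite{OAI} (see also \cite{Liu}). We use that theorem only here, so it is needed only for Theorem \ref{thm:moments}(i) with $M=1$.

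Thus there are $O_\eta(1)$ possibilities for $\Pi$. By Ramakrishnan \cite[Theorem 4.1.2]{Ram}, $\Pi$ determines $f$ up to a quadratic twist. A character relating two forms of level $N$ is unramified at the primes not dividing $N$, which gives (i). A character relating two forms of square-free level is unramified at every prime, which gives (ii). \qed

\subsection{Proof of Lemma \ref{lem:reduce}}
Let $X=kN$ be large and put $g(n)=\mu^2(n)\lambda_f(n)$. Comparing Euler products, we have
\[
\sum_n\frac{g(n)}{n^s}=L(s,f)G_1(s),\qquad D(s):=\sum_n\frac{g(n)^2}{n^s}=\zeta(s)L(s,\Pi)G_2(s),
\]
where $G_1,G_2$ are holomorphic and $O_\eps(X^\eps)$ on $\Re s\ge1/2+\eps$, and $G_2(1)\gg_\eps X^{-\eps}$. Also $L(1,\Pi)\gg_\eps X^{-\eps}$ by \cite{HL}.

Fix a small $\eta>0$, set $x=X^{10\eta}(kN^{1/2}+B_f^2)$, and suppose that $p_f>2xX^\eta$. Then $g(n)\ge0$ for $n\le2xX^\eta$. As in \cite{IKS}, a smooth majorant and the convexity bound for $L(s,f)$ bound the sum of $g(n)$. Since $|g(n)|\ll n^\eps$, we obtain
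\[
\sum_{n\le xX^\eta}g(n)^2\ll X^{O(\eps)}(xX^\eta)^{1/2}(k^2N)^{1/4}\ll xX^{-4\eta}
\]
when $\eps$ is small in terms of $\eta$. Now consider
\[
\Sigma=\frac1{\sqrt{8\pi}}\sum_n\frac{g(n)^2}n e^{-\log^2(n/x)/8}=\frac1{2\pi i}\int_{(2)}D(s)x^{s-1}e^{2(s-1)^2}ds .
\]
The terms with $n\notin[xX^{-\eta},xX^\eta]$ are negligible, so $\Sigma\ll X^{-3\eta}$. On the line $\Re s=1/2+\eps$, the three lines theorem gives $L(s,\Pi)\ll X^{O(\eps)}(1+B_f)e^{(\Im s)^2}$. Moving the contour there, we find
\[
\Sigma=L(1,\Pi)G_2(1)+O(X^{-4\eta})\gg X^{-2\eps},
\]
which is a contradiction. \qed

\section{Proof of the bound for the adjoint $L$-function}\label{sec:adjoint}

We now prove Proposition \ref{prop:adjoint}. By \eqref{eq:convex} we may assume that $M$ is large, that $M\ge kR$ and that $B_f\ge1$. In particular $\Pi$ is cuspidal. We write $a\lesssim b$ if $|a|\ll_\eps(kR)^{A}M^\eps b$ with $A$ absolute.

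Let the maximum defining $B_f$ be attained at $t_0$, and put $s_0=1/2+it_0$. By convexity, $t_0^2\ll\log M$. The three lines theorem shows that $e^{(s-1/2)^2}L(s,\Pi)\ll B_f$ for $|\Re s-1/2|\le1/\log M$, so the derivative of this function is $O(B_f\log M)$ on the critical line. Hence
\begin{equation}\label{eq:large}
|L(s_0+\nu_i,\Pi)|\ge B_f/2\qquad(\nu\in\mathcal V,\ 1\le i\le4),
\end{equation}
where $\mathcal V$ is the set of $\nu\in(i\R)^4$ with $\sum_i\nu_i=0$, $|\nu_i|\le(\log M)^{-2}$ and $|\nu_i-\nu_j|\ge(\log M)^{-3}$ for $i\ne j$. This set has measure $\gg(\log M)^{-6}$.

Let $G=\mathrm{PGL}_4$, and embed $H=\GL_3$ by $h\mapsto\diag(h,1)$. Write $[H]=H(\Q)\backslash H(\A)$, write $[H]^1$ for its part with $|\det h|=1$, and put $K_p=G(\Z_p)$. The groups $K_p$ and $\GL_n(\Z_p)$ have volume $1$. We denote the standard basis vectors by $e_i$, the matrix units by $e_{ij}$, and the upper unipotent subgroup of $\GL_n$ by $U_n$. For $\nu\in\mathcal V$, let $\pi=\pi_\nu$ be the representation of $G(\A)$ unitarily induced from $|\cdot|^{\nu_1},\dots,|\cdot|^{\nu_4}$.

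\subsection{Test vectors}
Let $\psi$ be the standard additive character. At each place $v$, realise $\pi_v$ and $\Pi_v$ in their Whittaker models for $\psi$ and $\bar\psi$ respectively, and put
\[
Z_v(s,W,W')=\int_{U_3\backslash H}W(h)W'(h)|\det h|^{s-1/2}dh .
\]
We use the local theory of \cite{JPSS,Jac1}. The quotient $Z_v/L(s,\pi_v\times\Pi_v)$ is entire, and is a Laurent polynomial in $p^{-s}$ when $v=p$. Multiplying it by the $\eps$-factor gives, up to sign, the same quotient for $(1-s,\widetilde W,\widetilde W')$, where $\widetilde W(g)=W(w_0\,{}^tg^{-1})$. On a generic unitary representation of $\GL_n$ we use the norm $\|W\|^2=\int_{U_{n-1}\backslash\GL_{n-1}}|W|^2$. It is $\GL_n$-invariant, it satisfies $\|\widetilde W\|=\|W\|$, and the Jacquet integral on $\pi_\infty$ is an isometry for it up to a constant independent of $\nu$; see \cite[Appendix A]{FLO}.

Let $W_p^0\in\pi_p$ be the spherical vector with $W_p^0(1)=1$. For $p\mid M$, let $\Gr$ be the set of planes in $\F_p^4=\F_p^3\oplus\F_pe_4$, and let $J_p\subset K_p$ be the stabiliser of $V_0=\langle e_1,e_2+e_4\rangle$. The $H(\F_p)$-orbit of $V_0$ is
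\[
\Omega=\{\langle x,y+e_4\rangle:\ x,y\in\F_p^3\text{ linearly independent}\},
\]
and $|\Omega|\asymp|\Gr|\asymp p^4$. To such a plane we attach the flag $(\langle x\rangle,\langle x,y\rangle)$ in $\F_p^3$. For $\kappa\in H(\Z_p)$, the flag of $\kappa V_0$ is the image under $\kappa$ of the standard flag. We call it the flag of $\kappa$.

\begin{lemma}\label{lem:steinberg}
Let $p\mid M$, and let $W_p'\in\Pi_p$ be the Iwahori-fixed vector with $W_p'(1)=1$. Then $\|W_p'\|^2\ll p$. There is a $J_p$-fixed $W_p\in\pi_p$ with $\|W_p\|\ll\|W_p^0\|$ and
\[
Z_p(s,W_p,W_p')=C_p\,p^{4(s-1/2)}L(s,\pi_p\times\Pi_p),\qquad|C_p|\asymp p^{-3/2}.
\]
\end{lemma}

\begin{proof}
For $a=\diag(a_1,a_2,a_3)$, with the $a_i$ powers of $p$ and $a_4=1$, write $|a_i/a_{i+1}|=p^{l_i}$ and $\Delta(a)=p^{2l_1+2l_2}$. For a permutation matrix $w$ of length $\ell(w)$ one has
\begin{equation}\label{eq:St}
W_p'(aw)=(-p)^{-\ell(w)}\Delta(a)
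\end{equation}
provided that, for each $i\in\{1,2\}$, either $l_i\le0$, or $l_i=1$ and $w^{-1}(i)>w^{-1}(i+1)$. Otherwise $W_p'(aw)=0$; see \cite{BK}. Summing geometric series gives $\|W_p'\|^2\ll p$.

\emph{The shape of the integral.} Let $W$ be $J_p$-fixed. For $\kappa\in K_p$ the value $W(a\kappa)$ depends only on $a$ and $V=\kappa V_0$, and we write it as $W(a,V)$. For $n\in U_4(\Z_p)$ we have $W(a,nV)=\psi(\sum_in_{i,i+1}a_i/a_{i+1})W(a,V)$. So $W(a,\cdot)=0$ unless all $l_i\le1$. If $l_i=1$, then $W(a,\cdot)$ vanishes on the $U_4(\F_p)$-orbit of $\langle e_j,e_{j'}\rangle$ unless $\{j,j'\}$ contains $i+1$ but not $i$. Thus two consecutive $l_i$ cannot both be $1$. Since $|\det a|=p^{l_1+2l_2+3l_3}$, on the support we have $|\det a|\le p^4$, with equality only at $a_0=\diag(p^{-2},p^{-1},p^{-1})$.

It follows that $Z_p/L=p^{4s}Q(p^{-s})$ for a polynomial $Q$. The vector $\widetilde W$ is also fixed by the stabiliser of a plane, so it gives a polynomial $\widetilde Q$ in the same way. The conductor of $\pi_p\times\Pi_p$ is $p^8$, so the functional equation says that $\widetilde Q(p^{s-1})$ is a non-zero constant multiple of $Q(p^{-s})$. Hence $Q$ is constant, and $Z_p$ has the stated form with
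\[
C_p=\Delta(a_0)^{-1}\int_{H(\Z_p)}W(a_0\kappa)W_p'(a_0\kappa)\,d\kappa .
\]

Put $V_1=\langle e_2,e_4\rangle$. The function $W(a_0,\cdot)$ is supported on the planes $\langle e_2+xe_1,\,e_4+ye_3+ze_1\rangle$ with $x,y,z\in\F_p$, where it equals $\psi((x+y)/p)W(a_0,V_1)$. Such a plane lies in $\Omega$ when $(y,z)\ne(0,0)$. By \eqref{eq:St}, the corresponding value of $W_p'$ is $-p\,\bar\psi(x/p)$ if $y=0$, and $\bar\psi(x/p)$ if $y\ne0$. Therefore
\begin{equation}\label{eq:Cp}
C_p=\frac{p\big(-p(p-1)-p\big)}{p^2|\Omega|}W(a_0,V_1)=-\frac p{|\Omega|}W(a_0,V_1).
\end{equation}

\emph{The choice of vector.} Take $\kappa_1\in K_p$ with $\kappa_1V_0=V_1$, and put $g_0=a_0\kappa_1$ and $J'=g_0J_pg_0^{-1}$. With probability measures on compact groups, define
\[
W_p(g)=p^{3/2}\int_{J_p}W_p^0(gjg_0^{-1})\,dj,\qquad\text{so that}\qquad W_p(a_0,V_1)=p^{3/2}\int_{J'}W_p^0(j)\,dj .
\]
The group $J'$ is the stabiliser of the two lattices $\Lambda=\diag(p^{-1},p^{-1},1,1)\Z_p^4$ and $\diag(p^{-1},1,1,p)\Z_p^4$. In the natural basis of $\Lambda/p\Lambda$, the second lattice is the plane $\langle\bar e_1,\bar e_3\rangle$, and $\Z_p^4$ is the plane $\langle\bar e_3,\bar e_4\rangle$. So the $J'$-orbit of $\Z_p^4$ consists of the $p(p+1)^2$ planes that meet $\langle\bar e_1,\bar e_3\rangle$ in a line. As $W_p^0$ vanishes on non-dominant diagonal matrices, only the open Bruhat cell contributes. The planes of the orbit in this cell are the $p^3$ lattices $u\Z_p^4$ with
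\[
u\in U':=1+p^{-1}(\Z_pe_{13}+\Z_pe_{14}+\Z_pe_{24})\subset J',
\]
and $W_p^0(u)=1$. So $W_p(a_0,V_1)=p^{7/2}/(p+1)^2$, and \eqref{eq:Cp} gives $|C_p|\asymp p^{-3/2}$.

Finally, $\|W_p\|^2\le p^3\int_{U'}\langle\pi(u)W_p^0,W_p^0\rangle\,du$. The subgroup $U'\cap K_p$ has measure $p^{-3}$. The other elements of $U'$ have Cartan type $(1,0,0,-1)$ or $(1,1,-1,-1)$, where a tempered spherical function is $O(p^{-3})$ by Macdonald's formula. Hence $\|W_p\|\ll\|W_p^0\|$.
\end{proof}

Where $\Pi_p$ is unramified we use the normalised spherical vectors and put $J_p=K_p$. Suppose that $p\mid R$ and that $\Pi_p$ has conductor $p^n$ with $n\ge1$. Let $W_p'$ be the newvector with $W_p'(1)=1$. As in \cite{BKL}, let $W_p$ be the average of $\bar\psi(x_3)\pi\left(\begin{smallmatrix}1_3&x\\0&1\end{smallmatrix}\right)W_p^0$ over $x\in(p^{-n}\Z_p/\Z_p)^3$. Then $\|W_p\|\le\|W_p^0\|$, and $W_p$ is fixed by the principal congruence subgroup $J_p$ of level $p^{2n}$. On $H$ it is the restriction of $W_p^0$ to the matrices with last row congruent to $(0,0,1)$ modulo $p^n$. The formula for $W_p'$ in terms of Schur polynomials \cite[Theorem 4.1]{Miy} and Cauchy's identity now give
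\begin{equation}\label{eq:ramified}
\|W_p'\|\ll1,\qquad Z_p(s,W_p,W_p')=C_pL(s,\pi_p\times\Pi_p),\qquad C_p\asymp p^{-3n}.
\end{equation}

At the real place, let $\mathcal S_j$ be the Sobolev norm of order $j$ built from $\|\cdot\|$.

\begin{lemma}\label{lem:arch}
There are $W_\infty'\in\Pi_\infty$ with $\mathcal S_j(W_\infty')\ll_jk^{O_j(1)}$, and a smooth function $0\le\beta_\infty\lesssim1$ supported in a small fixed neighbourhood of $1\in G(\R)$, with the following property. For each $\nu\in\mathcal V$ there is $W_1\in\pi_\infty$ with $\|W_1\|\lesssim1$ such that $W_\infty=\pi(\beta_\infty)W_1$ satisfies
\[
1\lesssim|Z_\infty(s_0,W_\infty,W_\infty')|,\qquad Z_\infty(s,W_\infty,W_\infty')\lesssim(1+|s|)^{-10}\quad(-\tfrac12\le\Re s\le2).
\]
\end{lemma}

\begin{proof}
We use two facts from Jacquet \cite{Jac2}. First, every smooth equivariant function on $\GL_{n-1}(\R)$ that is compactly supported modulo $U_{n-1}$ is the restriction of a vector in the Whittaker model. Second, the Lie algebra of $\GL_n$ acts on these restrictions by differential operators with smooth coefficients, which are polynomial in the infinitesimal character. (This is because the enveloping algebra of $\mathfrak{gl}_n$, modulo the Whittaker relations, is spanned by products of central elements with elements of the enveloping algebra of $\mathfrak{gl}_{n-1}$.)

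Let $W_\infty'$ restrict to a fixed such function with value $1$ at the identity. Its Sobolev norms are then polynomial in $k$. By Sobolev's inequality, so are its derivatives on compact sets.

For a Whittaker function in Iwasawa coordinates, multiplication by $a_i/a_{i+1}$ amounts to differentiation along a bounded element of the Lie algebra. Hence, for some absolute $j$, any $W\in\pi_\infty$ and $1\le\sigma\le3$,
\begin{equation}\label{eq:archRS}
\int_{U_3\backslash H}\frac{|W_\infty'(h)|^2|\det h|^\sigma}{(1+|h_3|)^{10}}\,dh\ll\mathcal S_j(W_\infty')^2,\qquad\int_{U_3\backslash H}|W(h)|^2(1+|h_3|)^{10}dh\ll\mathcal S_j(W)^2,
\end{equation}
where $h_3$ is the last row of $h$. We apply Cauchy--Schwarz and integrate by parts along the centre of $H$. For a larger $j$ this gives
\begin{equation}\label{eq:archZ}
Z_\infty(s,W,W_\infty')\ll k^{O(1)}\mathcal S_j(W)(1+|s|)^{-10}
\end{equation}
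when $1\le\Re s\le2$. The functional equation gives the same bound on $\Re s=-1/2$. The factor $L(s,\Pi_\infty)=\Gamma_\R(s+1)\Gamma_{\mathbb C}(s+k-1)$ has no pole in $\Re s>-1$, so Phragm\'en--Lindel\"of extends \eqref{eq:archZ} to $-1/2\le\Re s\le2$.

Fix $0\le\chi\in C_c^\infty(U_3\backslash H)$ with $\chi(1)>0$, and let $W_1$ restrict to $\overline{W_\infty'}\,\chi\,|\det|^{-it_0}$. Its Sobolev norms are polynomial in $k\log M$, and $Z_\infty(s_0,W_1,W_\infty')=\int|W_\infty'|^2\chi\gg k^{-O(1)}$. Let $\beta_\infty$ be a bump function of integral $1$ and radius $\rho=(k\log M)^{-C}$. Then $\mathcal S_j(W_\infty-W_1)\ll\rho\,\mathcal S_{j+1}(W_1)$, and the lemma follows from \eqref{eq:archZ} if $C$ is a large absolute constant.
\end{proof}

\subsection{Cancellation on the Grassmannian}
Call a function $\varphi$ on the flags of $\F_p^3$ \emph{harmonic} if it sums to zero over the flags with any given line, and over the flags with any given plane. Let $\iota\varphi$ be its pull-back to $\Omega$, extended by zero to $\Gr$. We give the flags the uniform probability measure, and each point of $\Gr$ mass $1/|\Omega|$. Then $\iota$ is an isometry, and $\iota\varphi$ is invariant under the group $T$ of matrices $t_\lambda=\diag(1,1,1,\lambda)$. For a column vector $b$ and a row vector $c$, let $S(b)$ be the set of flags whose plane contains $b$, and $S^*(c)$ the set of flags whose line is killed by $c$.

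\begin{lemma}\label{lem:finite}
Let $P=\theta\binom b1(c\ \ 1)$, with $\theta\ne0$, be an idempotent $4\times4$ matrix over $\F_p$. Let $\mathsf e_P$ be the operator of averaging over the group $\{1+(\lambda-1)P:\lambda\in\F_p^\times\}$. For harmonic $\varphi$, and for both $S=S(b)$ and $S=S^*(c)$,
\[
\|\mathsf e_P\,\iota\varphi\|^2\ll p^{-1/2}\|\varphi\|^2+\|\mathbf 1_S\varphi\|^2 .
\]
\end{lemma}

\begin{proof}
The duality $V\mapsto V^\perp$, $g\mapsto{}^tg^{-1}$ exchanges the two cases, so we take $S=S(b)$. For $a\in\F_p$ put $u(a)=\left(\begin{smallmatrix}1_3&ab\\0&1\end{smallmatrix}\right)$ and $\bar u(a)=\left(\begin{smallmatrix}1_3&0\\ac&1\end{smallmatrix}\right)$. Write $\iota\varphi=\xi_0+\xi$, where $\xi_0$ is the average of $u(a)\iota\varphi$ over $a$. Both parts are $T$-invariant.

The matrix $u(a)$ fixes the planes inside $\F_p^3$, and sends $\langle x,y+e_4\rangle$ to $\langle x,y+ab+e_4\rangle$. The planes with $x,y,b$ dependent form a stable set, which meets $\Omega$ in the preimage of $S$. They contribute at most $\|\mathbf 1_S\varphi\|^2$ to $\|\xi_0\|^2$. If $x,y,b$ are independent, then $\langle x,y+ab\rangle$ runs over all planes containing $x$ except $\langle x,b\rangle$. By harmonicity, $\xi_0$ then takes the value $-\varphi(\langle x\rangle,\langle x,b\rangle)/p$. There are at most $p^2$ such planes for each line $\langle x\rangle$. So $\|\xi_0\|^2\le2\|\mathbf 1_S\varphi\|^2$, and it remains to show that $\|\mathsf e_P\xi\|^2\ll p^{-1/2}\|\xi\|^2$.

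The invertible matrices $z_\alpha=\diag(1_3+\alpha bc,\,1+\alpha cb)$ form an abelian group that commutes with $T$, $P$ and every $u(a)$. We may therefore assume that $\xi$ is an eigenvector of this group, while keeping the properties that $\xi$ is $T$-invariant and that $\sum_au(a)\xi=0$. These properties imply $\langle u(a)\xi,\xi\rangle=-\|\xi\|^2/(p-1)$ for $a\ne0$. The Gram matrix of the vectors $u(a)\xi$ thus has norm at most $2\|\xi\|^2$, and so
\begin{equation}\label{eq:bessel}
\sum_{a\in\F_p}|\langle u(a)\bar u(1)\xi,\xi\rangle|^2\le2\|\xi\|^4 .
\end{equation}

Let $\mu=\lambda-1$, and suppose that $\mu\ne0$ and $1+\mu\theta\ne0$. Using $\theta(1+cb)=1$, one checks that
\[
1+\mu P=u(\alpha)\,\bar u(\alpha\alpha')\,z_\alpha\,t_{\alpha'},\qquad\alpha=\frac{\mu\theta}{1+\mu\theta},\quad\alpha'=\frac{(1+\mu\theta)^2}\lambda .
\]
Conjugation by an element of $T$ turns $u(\alpha)\bar u(\alpha\alpha')$ into $u(\alpha^2\alpha')\bar u(1)$. Hence
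\[
|\langle(1+\mu P)\xi,\xi\rangle|=\big|\big\langle u\big(\theta^2(\lambda-1)^2/\lambda\big)\bar u(1)\xi,\xi\big\rangle\big| .
\]
The map $\lambda\mapsto\theta^2(\lambda-1)^2/\lambda$ is at most two-to-one, and we have excluded at most two values of $\lambda$. Cauchy--Schwarz and \eqref{eq:bessel} give $\|\mathsf e_P\xi\|^2=\langle\mathsf e_P\xi,\xi\rangle\le(2+2\sqrt p)\|\xi\|^2/(p-1)$.
\end{proof}

\subsection{The mass on the exceptional flags}
Let $\phi\in\Pi$ be the cusp form with Whittaker function $\prod_vW_v'$. Put $Y=M^{1/20}$ and
\[
\Phi(h)=\phi(h)\,|\det h|^{it_0}\,\mathbf 1_{[1/Y,Y]}(|\det h|).
\]
We represent the points of $[H]$ as $h=x\kappa$, where $\kappa\in H(\hat\Z)$ and $x$ lies in a fundamental domain for $H(\Z)\backslash H(\R)$. For $D\mid M$ and $d\ge1$, let $n_D(h,d)$ be the number of non-zero columns $b\in\Z^3$ such that $|x^{-1}b|\le d$ and the flag of $\kappa_p$ lies in $S(b)$ for every $p\mid D$. Define $n_D^*(h,d)$ in the same way, using non-zero rows $c$ with $|cx|\le d$ and the sets $S^*(c)$.

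\begin{lemma}\label{lem:mass}
For $D\mid M$ and $1\le d,d'\le M$,
\[
\int_{[H]}|\Phi(h)|^2\Big(n_D(h,d)\big(1+n_1^*(h,d')\big)+n_D^*(h,d')\Big)dh\lesssim MY(dd')^3D^{-1/2}.
\]
\end{lemma}

\begin{proof}
Unfold the Rankin--Selberg integral of $|\phi|^2$ against the spherical mirabolic Eisenstein series at $s=1+\eps$. The unramified primes contribute at most $\zeta(1+\eps)^9$, and the real place is bounded by \eqref{eq:archRS}. If $W_p'$ is fixed by the principal congruence subgroup of level $p^n$, then it is supported on $l_1,l_2\le n$, and its local integral is $O(p^{3n\eps}\|W_p'\|^2)$. The same applies to the form $\phi({}^th^{-1})$. By Lemma \ref{lem:steinberg} and \eqref{eq:ramified} we obtain
\begin{equation}\label{eq:RS}
\int_{[H]^1}|\phi(h)|^2\Big(\sum_{c\ne0}|cx|^{-3-3\eps}+\sum_{b\ne0}|x^{-1}b|^{-3-3\eps}\Big)dh\ll_\eps k^{O(1)}M^{1+O(\eps)}.
\end{equation}

Rescale the lattice $x^{-1}\Z^3$ to covolume $1$, and let $1/\hgt(h)$ be the least length of a non-zero vector in it or in its dual. Then \eqref{eq:RS} gives $\int_{[H]^1}|\phi|^2\hgt^3\lesssim M$. On the slice $|\det h|=y$, Minkowski's second theorem gives
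\[
1+n_1(h,d)\ll d^3\max(1,y)\hgt(h),\qquad1+n_1^*(h,d')\ll d'^3\max(1,1/y)\hgt(h).
\]

The element $\varpi_p=e_{12}+e_{23}+pe_{31}\in H(\Q_p)$ normalises the Iwahori subgroup, so $|\phi|$ is right $\varpi_p$-invariant for $p\mid M$. Let $\varpi=\prod_{p\mid D}\varpi_p$, so that $|\det\varpi|=1/D$. The flag conditions say that $b\in\kappa_p\varpi_p\Z_p^3$ and $c\kappa_p\in\Z_p^3\varpi_p$ respectively. So $n_D(h,d)=n_1(h\varpi,d)$ and $n_D^*(h,d')=n_1^*(h\varpi^{-1},d')$. Integrating over the slice, for $1/Y\le y\le Y$, we deduce from \eqref{eq:RS} that
\[
\int|\phi|^2n_D\lesssim Md^3y/D,\qquad\int|\phi|^2n_D^*\lesssim Md'^3/(yD).
\]
By Cauchy--Schwarz and $n_D\le n_1$,
\[
\int|\phi|^2n_D\hgt\le\Big(\int|\phi|^2n_D\Big)^{1/2}\Big(\int|\phi|^2n_1\hgt^2\Big)^{1/2}\lesssim Md^3\max(1,y)D^{-1/2}.
\]
The lemma follows on combining these bounds and integrating over $y$.
\end{proof}

\subsection{The amplified Poincar\'e series}
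Let $\ell,\ell_1,\ell_2$ run over the primes in $[Y,2Y]$ that do not divide $N$. Let $\mathcal T_\ell$ be $\ell^{-3/2}$ times the Hecke operator attached to $K_\ell\diag(\ell,1,1,1)K_\ell$. Define $\beta\ge0$ on $G(\A)$ to be $\beta_\infty$ at the real place, $\operatorname{vol}(J_p)^{-1}\mathbf 1_{J_p}$ at each $p\mid N$, and $\sum_\ell\mathcal T_\ell$ on the remaining places. Put
\[
\mathcal P(g)=\int_{[H]}\Phi(h)\sum_{\gamma\in G(\Q)}\beta(h^{-1}\gamma g)\,dh .
\]
This function does not depend on $\nu$, and it decays rapidly on $[G]=G(\Q)\backslash G(\A)$ because $\phi$ is cuspidal.

\begin{lemma}\label{lem:norm}
We have $\|\mathcal P\|_2^2\lesssim MY+M^{3/4}Y^6$.
\end{lemma}

\begin{proof}
With $F=\beta*\beta^*$ we have
\[
\|\mathcal P\|_2^2=\sum_{\gamma\in G(\Q)}\iint\Phi(h_1)\overline{\Phi(h_2)}\,F(h_1^{-1}\gamma h_2)\,dh_1\,dh_2,
\]
where $h_i=x_i\kappa_i$ run over our representatives for $[H]$.

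\emph{The terms with $\gamma\in H(\Q)$.} These unfold to the inner product of $\Phi$ with its convolution by $F|_H$. At $p\mid M$ the function $F_p|_H$ has integral $|\Gr|/|\Omega|\ll1$. The real place and the primes dividing $R$ contribute $\lesssim1$. The restriction of $\mathcal T_\ell$ to $H$ is supported on the double cosets of $\diag(\ell,1,1)$ and $\ell^{-1}1_3$. These act on $\phi$ by $\ell\lambda_\Pi(\ell)$ and $1$, and each merely translates the function of $|\det h|$ in $\Phi$. So a pair $\ell_1\ne\ell_2$ contributes a factor $O(1/Y)$. Next, $\mathcal T_\ell\mathcal T_\ell^*$ is a bounded multiple of the identity plus $\ell^{-3}$ times the double coset of $\diag(\ell,1,1,\ell^{-1})$. The latter restricts to three double cosets of $H$, each with eigenvalue $O(\ell^2)$. So a pair $\ell_1=\ell_2$ contributes $O(1)$. By \eqref{eq:RS}, the total is $\lesssim MY$.

\emph{Parametrising the other terms.} The coset $\gamma H(\Q)$ is determined by the idempotent
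\[
P=\gamma e_{44}\gamma^{-1}=\frac1m\binom bd(c\ \ d'),\qquad m=cb+dd',
\]
where the column and the row are primitive integer vectors. We have $(b,c)\ne(0,0)$ when $\gamma\notin H(\Q)$. If $\gamma$ contributes, then $(m,N)=1$ and $x_1^{-1}Px_1$ is close to $e_{44}$. After adjusting signs, this gives
\begin{equation}\label{eq:support}
d,d'\ge1,\qquad dd'\asymp m,\qquad|x_1^{-1}b|\le d,\qquad|cx_1|\le d'.
\end{equation}
Let $F^+$ be $F$ with its components at $p\mid M$ replaced by $\mathbf 1_{K_p}$. We claim that
\begin{equation}\label{eq:weight}
\int_{H(\A)}F^+(h_1^{-1}\gamma h)\,dh\lesssim Y^3m^{-3},
\end{equation}
and that the integral vanishes unless $m\le4Y^2$.

The real place and the primes dividing $N$ contribute $\lesssim1$. At any other prime $p$, the map $h\mapsto\gamma h\Z_p^4$ identifies $H(\Q_p)/H(\Z_p)$ with the homothety classes of $P$-stable lattices. So the local integral of $\mathcal T_\ell$ is $\ell^{-3/2}$ times the number of $P$-stable sublattices of index $\ell$ in $\Z_\ell^4$. If $\ell\nmid m$ there are $O(\ell^2)$ of these. If $\ell\mid m$, then exactly one sublattice of index $\ell$ lowers the denominator of $P$, namely the kernel of $(c\ \ d')$ modulo $\ell$, and it lowers it by a factor $\ell$. Dually, the same counts hold for $\mathcal T_\ell^*$. So the pair $(\ell_1,\ell_2)$ contributes only if $m\mid\ell_1\ell_2$. If $\ell_1\ne\ell_2$, it contributes $O(Y)$, $O(Y^{-1})$ or $O(Y^{-3})$ according as $m$ has $0$, $1$ or $2$ prime factors. If $\ell_1=\ell_2$, applying the counts twice gives $O(Y)$, $O(1)$ or $O(Y^{-3})$ for $m=1$, $\ell_1$ or $\ell_1^2$. Summing over the pairs proves the claim.

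\emph{Cancellation at $p\mid M$.} Let $\varphi_h$ be the function obtained from $\Phi(x\kappa)$ by letting the components $\kappa_p$ with $p\mid M$ vary. It is a function of one flag for each $p\mid M$. It is harmonic in each variable, because the Steinberg representation has no vector fixed by a parahoric subgroup larger than the Iwahori. For $\gamma\in K_p$ we have $F_p(\kappa_1^{-1}\gamma\kappa_2)=|\Gr|\,\mathbf 1[\kappa_1V_0=\gamma\kappa_2V_0]$. Averaging over these components therefore replaces the integrand of the term $\gamma$ by
\[
F^+(h_1^{-1}\gamma h_2)\,\langle\iota\varphi_{h_1},\gamma\,\iota\varphi_{h_2}\rangle\prod_{p\mid M}\frac{|\Gr|}{|\Omega|},
\]
where $\iota$, and $\mathsf e_P$ below, now denote tensor products over $p\mid M$. The function $\gamma\,\iota\varphi_{h_2}$ is invariant under $\gamma T\gamma^{-1}=\{1+(\lambda-1)P\}$. So the inner product is at most $\|\mathsf e_P\iota\varphi_{h_1}\|\,\|\varphi_{h_2}\|$ in absolute value. By Cauchy--Schwarz and the symmetry $F^+(g^{-1})=F^+(g)$, the terms with $\gamma\notin H(\Q)$ contribute $\lesssim(\Sigma_1\Sigma_2)^{1/2}$, where
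\[
\Sigma_1=\int_{[H]}\sum_{P\ne e_{44}}\|\mathsf e_P\iota\varphi_{h_1}\|^2\int_{H(\A)}F^+(h_1^{-1}\gamma h)\,dh\,dh_1
\]
and $\Sigma_2$ is the same expression without $\mathsf e_P$.

Lemma \ref{lem:finite} is an inequality between positive semidefinite Hermitian forms, so it passes to tensor products. We use it at the primes $p\mid M$ with $p\nmid dd'$, and the trivial bound at the others. This gives
\[
\|\mathsf e_P\iota\varphi_h\|^2\lesssim\sum_{D\mid M}\Big(\frac{D\,(dd',M)}M\Big)^{1/2}\Big\|\varphi_h\prod_{p\mid D}\mathbf 1_{S_p}\Big\|^2,
\]
where we take every $S_p$ to be $S(b)$ if $b\ne0$, and $S^*(c)$ if $b=0$. Now \eqref{eq:support}, \eqref{eq:weight} and Lemma \ref{lem:mass} yield
\[
\Sigma_1\lesssim\sum_{dd'\ll Y^2}\frac{Y^3}{(dd')^3}\sum_{D\mid M}\Big(\frac{D\,(dd',M)}M\Big)^{1/2}\frac{MY(dd')^3}{D^{1/2}}\lesssim M^{1/2}Y^6 .
\]
In the same way, Lemma \ref{lem:mass} with $D=1$ gives $\Sigma_2\lesssim MY^6$.
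\end{proof}

\subsection{Proof of Proposition \ref{prop:adjoint}}
Let $E(v)$ be the Eisenstein series attached to $v\in\pi_\nu$. Bessel's inequality for the continuous spectrum gives
\[
\int_{\mathcal V}\ \sup_{v\in\pi_\nu,\ \|v\|\le1}\Big|\int_{[G]}E(v)\,\mathcal P\Big|^2|d\nu|\ll\|\mathcal P\|_2^2 .
\]
We may therefore fix $\nu\in\mathcal V$ for which the supremum is $\lesssim\|\mathcal P\|_2^2$.

Let $v\in\pi_\nu$ be the pure tensor defined as follows. Its real component has Jacquet integral $W_1$. Its component at $p$ is obtained from the unit spherical vector in the same way as $W_p$ is obtained from $W_p^0$. Then $\|v\|\lesssim1$. By the Casselman--Shalika formula, $E=E(\pi(\beta_\infty)v)$ has Whittaker function $\prod_{i<j}\zeta(1+\nu_i-\nu_j)^{-1}W_\infty\prod_pW_p$. The zeta values here have size $M^{o(1)}$.

Let $I(y)$ be the integral of $E\phi$ over the slice $|\det h|=y$ of $[H]$. The constant term of $E$ along the parabolic of type $(3,1)$ restricts to a sum of Eisenstein series on $H$, so it is orthogonal to $\phi$ on each slice. Hence $I(y)$ decays rapidly as $y\to\infty$. It also does so as $y\to0$, by the symmetry $g\mapsto{}^tg^{-1}$. For the same reason the usual unfolding applies (see also \cite{IY}). With Lemma \ref{lem:steinberg} and \eqref{eq:ramified} it gives, for all $s$,
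\begin{equation}\label{eq:global}
\int_0^\infty I(y)y^{s-1/2}\frac{dy}y=C\,M^{4(s-1/2)}Z_\infty(s,W_\infty,W_\infty')\prod_{i=1}^4L(s+\nu_i,\Pi),
\end{equation}
where $M^{-3/2}\lesssim|C|\lesssim M^{-3/2}$.

Apply Mellin inversion on the lines $\Re s=1+\eps$ and $\Re s=-\eps$, using Lemma \ref{lem:arch} on both and the functional equation of $L(s,\Pi)$ on the second. This gives $I(y)\lesssim M^{1/2}\min(y,1/y)^{1/2}$. So \eqref{eq:global} at $s=s_0$, together with \eqref{eq:large} and Lemma \ref{lem:arch}, shows that
\[
M^{-3/2}B_f^4\lesssim\Big|\int_{[H]}E\,\Phi\Big|+M^{1/2}Y^{-1/2}.
\]
Each $\mathcal T_\ell$ acts on $v$ by $\sum_i\ell^{-\nu_i}=4+o(1)$, there are $\gg Y/\log Y$ primes $\ell$, and $v$ is fixed by every $J_p$. Unfolding $\mathcal P$, we find
\[
\frac Y{\log Y}\Big|\int_{[H]}E\,\Phi\Big|\ll\Big|\int_{[H]}E(\pi(\beta)v)\,\Phi\Big|=\Big|\int_{[G]}E(v)\,\mathcal P\Big|\lesssim\|\mathcal P\|_2 .
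\]
By Lemma \ref{lem:norm} and the choice $Y=M^{1/20}$,
\[
B_f^8\lesssim M^4\big(Y^{-1}+Y^4M^{-1/4}\big)\ll M^{79/20}.
\]
Taking fourth roots proves the proposition. \qed

\end{document}
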